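\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\W}{\mathcal{W}}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\UW}{UW}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator*{\avg}{avg}

\begin{document}

\title[Positive isotropic curvature and $1$-width]{Positive isotropic curvature and \\ $1$-dimensional width}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a closed even-dimensional manifold with positive isotropic curvature has virtually free fundamental group. This follows from a bound on the Urysohn $1$-width in which the volume of unit balls enters logarithmically. The logarithm is optimal: in every dimension $n\ge4$ there are spheres with isotropic curvature at least $1$ and arbitrarily large $1$-width, so the metric form of Gromov's conjecture is false.
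\end{abstract}

\maketitle

\section{Introduction}

A Riemannian manifold $M$ of dimension $n\ge 4$ has \emph{isotropic curvature at least $\kappa$} if
\[
R_{1313}+R_{1414}+R_{2323}+R_{2424}-2R_{1234}\ge\kappa
\]
for every orthonormal $4$-frame; our sign convention makes $R_{ijij}$ a sectional curvature. Its \emph{Urysohn $1$-width} $\UW_1(M)$ is the infimum of the numbers $w$ such that $M$ maps continuously to a graph with all fibers of diameter at most $w$. Micallef and Moore~\cite{MM} proved that a closed simply connected manifold with positive isotropic curvature is a topological sphere. The condition also holds on $S^{n-1}\times S^1$ and is preserved by connected sums~\cite{MW}. These examples all look like graphs from a distance, and Gromov conjectured that this is always so (see \cite[\S3]{Gro}, and also \cite{Fra,RW}).

\begin{conjecture}[Gromov's isotropic curvature conjecture]\label{conj}
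Let $M$ be a closed Riemannian manifold of dimension $n\ge4$ with isotropic curvature at least $1$.
\begin{enumerate}
\item[(a)] The group $\pi_1(M)$ is virtually free.
\item[(b)] We have $\UW_1(M)\le C_n$ for a dimensional constant $C_n$.
\end{enumerate}
\end{conjecture}

Using minimal surfaces, Fraser~\cite{Fra} showed that $\pi_1(M)$ cannot contain $\mathbb Z^2$ when $n\ge5$. Part~(a) has been established by Ricci flow with surgery for $n=4$ \cite{Ham,CTZ}, for $n\ge12$ \cite{Bre,Hua}, and then for $n\ge9$ \cite{Che}. Ramachandran and Wolfson~\cite{RW} showed that (a) would follow in all dimensions from a conjectural relative of (b), namely that every contractible loop bounds within a uniformly bounded distance of itself. The parallel conjecture on fundamental groups under two-positive Ricci curvature was recently disproved~\cite{CZ}. We prove (a) in all even dimensions, without Ricci flow.

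\begin{theorem}\label{thm-group}
A closed Riemannian manifold of even dimension $n\ge4$ with positive isotropic curvature has virtually free fundamental group.
\end{theorem}

Dimensions $6$ and $8$ are not covered by the works above, and to our knowledge they are new. Our method does not reach the two remaining dimensions, $5$ and $7$. Schoen conjectured, more strongly, that a finite cover of $M$ is diffeomorphic to a connected sum of copies of $S^{n-1}\times S^1$, the empty sum being $S^n$ (see~\cite{GS}). We obtain this in dimension~$6$.

\begin{corollary}\label{cor}
A closed manifold of even dimension $n\ge6$ with positive isotropic curvature has a finite cover homeomorphic to a connected sum of copies of $S^{n-1}\times S^1$. For $n=6$ this cover is diffeomorphic to such a sum.
\end{corollary}

Theorem~\ref{thm-group} comes from applying the following estimate to the universal cover.

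\begin{theorem}\label{thm-width}
Let $M$ be a complete connected manifold of even dimension $n\ge4$ with isotropic curvature at least $1$ and $\Ric\ge-K$, where $K\ge0$. Suppose that every unit ball has volume at least $v\in(0,1]$, and that $\beta=\dim H_1(M;\RR)$ is finite. Then
\[
\UW_1(M)\le C(n,K)\,(\beta+1)\log\frac{\beta+2}{v}.
\]
\end{theorem}

The proof follows the scheme of Alpert, Balitskiy, and Guth~\cite{ABG}, a version of which also appears in the work of Chodosh, Li, and Liokumovich~\cite{CLL}. A wide component of a distance sphere produces a null-homologous cycle made of $\beta+1$ large triangles; the triangles go back to~\cite{GL} and the Betti number count to~\cite{BB}. Two distance functions cut out a piece of hypersurface crossing one side of one triangle. If the boundary of this piece can be filled nearby, the result is a closed hypersurface meeting the cycle exactly once, which is impossible.

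Isotropic curvature does not provide fillings in a neighborhood of bounded size. In even dimensions, however, it makes the Weitzenb\"ock term on $2$-forms positive \cite{MW,Sea}; Chow and Wan~\cite{CW} used this fact to prove bandwidth inequalities. We use it to build a filling which is spread over the whole manifold, but which decays exponentially both pointwise and in total mass. The pointwise decay controls its intersection with the geodesic sides of the triangles. The decay of mass controls its intersection with the remaining sides, whose length we cannot bound. This is where $v$ enters, and the next result shows that it has to.

\begin{theorem}\label{thm-example}
For all $n\ge4$ and $R\ge1$ there is a metric on $S^n$ with isotropic curvature at least $1$, sectional curvature at least $-6$, and unit balls of volume at least $e^{-C_nR}$, whose $1$-width is at least $R$. It contains a loop that is not null-homologous in its open $R$-neighborhood.
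\end{theorem}

Thus part (b) of Conjecture~\ref{conj} and its version for loops are false in every dimension, and the dependence on $v$ in Theorem~\ref{thm-width} is optimal. Neither of these two metric theorems is a consequence of the topological classification in the dimensions where that is known. The example is the boundary of a thin neighborhood of a large disk, a shape also considered in~\cite{ABG}. We take the disk to be hyperbolic. Since the spectrum of $\HH^2$ has positive bottom, the thickness can be a uniformly superharmonic function on a disk of any radius.

\begin{example}[Proof of Theorem~\ref{thm-example}]\label{ex}
Let $r$ be the distance to a point $o\in\HH^2$. Consider the hypersurface
\[
M=\{(x,y)\in\HH^2\times\RR^{n-1} : 100|y|^2=\sech r(x)-\sech 2R\}.
\]
In normal coordinates it is a smooth radial graph over $S^n$. On the dense set $0<r<2R$ its metric is
\[
(1+f'^2)\,dr^2+\sinh^2 r\,d\theta^2+f^2g_{S^{n-2}},\qquad 100f(r)^2=\sech r-\sech 2R.
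\]
Choose an orthonormal frame in which $E_1$ and $E_2$ point in the $r$ and $\theta$ directions. The curvature operator of this doubly warped product is diagonal in the basis $E_i\wedge E_j$. Denote its eigenvalues on $E_1\wedge E_2$, $E_1\wedge E_i$, $E_2\wedge E_i$, $E_i\wedge E_j$ (where $i,j\ge3$) by $k_0,k_1,k_2,k_3$. With $U=(1+f'^2)^{-1}$, they are
\[
k_0=-U+U^2f'f''\coth r,\quad k_1=-U^2\frac{f''}{f},\quad k_2=-U\frac{f'}{f}\coth r,\quad k_3=\frac{U}{f^2}.
\]
Put $\lambda=\sech r/(100f^2)\ge1$ and $Q=-f''/f$. Differentiating gives
\[
\frac{f'}{f}=-\frac\lambda2\tanh r,\qquad Q=\frac\lambda2+\frac{\lambda(\lambda-4)}{4}\tanh^2r\ \ge\ \max\Big(-1,-\frac\lambda4\Big).
\]
It follows that $f'^2\le\lambda/4$, so $U\lambda\ge4/5$. Also $f'f''\coth r=Q\sech r/200$ and $k_2=U\lambda/2$. Therefore
\begin{equation}\label{eq-k}
k_0,k_1,k_2\ge-\tfrac32,\qquad k_1+k_2\ge\tfrac14U\lambda\ge\tfrac15,\qquad k_3\ge100\,U\lambda\ge80.
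\end{equation}

Given an orthonormal $4$-frame, write $(e_1+\sqrt{-1}e_2)\wedge(e_3+\sqrt{-1}e_4)=\sum_{i<j}z_{ij}E_i\wedge E_j$. The isotropic curvature of the frame is $\sum_a k_ap_a$, where $p_a$ is the sum of $|z_{ij}|^2$ over the pairs $i<j$ of the type defining $k_a$. We have $\sum_a p_a=4$. Moreover, $\sum_j|z_{ij}|^2=2\sum_{l=1}^4\langle e_l,E_i\rangle^2\le2$ for each $i$, so $p_0+p_1\le2$ and $p_0+p_2\le 2$. These relations imply $p_0\le p_3$ and $|p_1-p_2|\le p_3$. With $\mu=\min(p_1,p_2)$ we get $4\le2\mu+3p_3$, and \eqref{eq-k} gives
\[
\sum_a k_ap_a\ \ge\ \tfrac15\mu-\tfrac32\big(p_0+|p_1-p_2|\big)+80p_3\ \ge\ \tfrac15\mu+77p_3\ \ge\ \tfrac25.
\]
By continuity, $M$ has isotropic curvature at least $2/5$ and sectional curvature at least $-3/2$ everywhere.

The map $(x,y)\mapsto\exp_o^{-1}(x)$ is $1$-Lipschitz from $M$ onto the Euclidean disk of radius $2R$, and it has a continuous section. This disk contains a square of side $2R$. By the Lebesgue covering lemma, any map from the square to a graph has a fiber meeting two opposite sides, so $\UW_1(M)\ge2R$. The image of the loop $\{r=2R\}$ winds around the origin, and the image of its open $2R$-neighborhood misses the origin. Hence the loop does not bound in that neighborhood.

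Finally, $M$ has diameter at most $4R+1$, and its volume is bounded below in terms of $n$. The Bishop--Gromov inequality shows that its unit balls have volume at least $e^{-C_nR}$. Halving all lengths gives the metric of Theorem~\ref{thm-example}.
\end{example}

\section{Proof of the main result}

We write $d(\cdot,\cdot)$ for distance, $B_r(x)$ for an open ball, and $\avg$ for the mean value over a set. On forms of every degree, including functions, $\Delta=d\delta+\delta d$ is the nonnegative Laplacian. On $2$-forms it equals $\nabla^*\nabla+\W$, where
\[
(\W\varphi)_{ij}=\sum_k(\Ric_{ik}\varphi_{kj}+\Ric_{jk}\varphi_{ik})-\sum_{k,l}R_{ijkl}\varphi_{kl}.
\]

We recall the computation from \cite{MW,Sea}. If $n=2m$, any $2$-form at a point can be written as $\varphi=\sum_a\lambda_a\,e^{2a-1}\wedge e^{2a}$ in an orthonormal basis. Let $S_{ab}$ be the sum of the four sectional curvatures $R_{ijij}$ with $i\in\{2a-1,2a\}$ and $j\in\{2b-1,2b\}$, and let $P_{ab}=R_{2a-1,2a,2b-1,2b}$. Isotropic curvature at least $1$ gives $S_{ab}\ge1+2|P_{ab}|$, so
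\begin{equation}\label{eq-MW}
\langle\W\varphi,\varphi\rangle=\sum_{a<b}\big((\lambda_a^2+\lambda_b^2)S_{ab}-4\lambda_a\lambda_bP_{ab}\big)\ \ge\ (m-1)|\varphi|^2\ \ge\ |\varphi|^2.
\end{equation}
This is all we use about isotropic curvature. Theorems~\ref{thm-group} and~\ref{thm-width} will follow from the next statement, in which $n$ may have either parity.

\begin{theorem}\label{thm-gen}
Let $M$ be a complete connected $n$-manifold with $\W\ge1$ on $2$-forms and $\Ric\ge-K$, where $K\ge0$. Suppose that every unit ball has volume at least $v\in(0,1]$, and that $\beta=\dim H_1(M;\RR)$ is finite. Then for all $p\in M$ and $r\ge0$, every connected component of the shell $\{x:|d(p,x)-r|<1\}$ has diameter at most $C(n,K)(\beta+1)\log((\beta+2)/v)$.
\end{theorem}

From now on, $C$ denotes positive constants depending only on $n$ and $K$. We think of a closed $2$-form as a cycle of codimension $2$, and of a primitive as a filling of it. The following lemma replaces the assumption in~\cite{ABG} that such cycles bound nearby.

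\begin{lemma}\label{lem-fill}
There is $\alpha=\alpha(n,K)>0$ with the following property. Let $M$ be as in Theorem~\ref{thm-gen}, and let $\omega$ be a smooth closed $2$-form supported in a compact set $Z$. Then $\omega=d\tau$ for a smooth $1$-form $\tau$ such that:
\begin{enumerate}
\item if $d(x,Z)\ge4$, then $|\tau(x)|\le Ce^{-\alpha d(x,Z)}\sup|\omega|$;
\item if $Y\subset M$ is $\frac13$-separated and $d(Y,Z)\ge\rho\ge4$, then
\[
\sum_{y\in Y}\ \sup_{B_1(y)}|\tau|\ \le\ \frac Cv\,e^{-\alpha\rho}\int_M|\omega|.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Exhaust $M$ by smooth precompact domains $\Omega$, taking $\Omega=M$ if $M$ is closed. The Dirichlet Green functions $G_\Omega$ of the scalar operator $\Delta+1$ increase to a symmetric kernel $G(x,y)$.

Choose $k\ge1$ with $(n-1)k^2\ge K$, and $\alpha\in(0,1)$ with $\alpha^2+\alpha(n-1)k\le\frac12$. Fix $x$ and let $w=\cosh(\alpha d(x,\cdot))$. Laplacian comparison, together with the inequality $\tanh\alpha s\le\tanh ks$, gives $-\Delta w\le w/2$ in the sense of distributions. So $(\Delta+1)w\ge w/2$, and the maximum principle gives $\int G_\Omega(x,y)w(y)\,dy\le2w(x)=2$. Hence
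\begin{equation}\label{eq-green}
\int_M G(x,y)\,e^{\alpha d(x,y)}\,dy\le4\qquad\text{for all }x\in M.
\end{equation}
Put $h(x)=\int G(x,y)|\omega(y)|\,dy$. Applying \eqref{eq-green} in each of the two variables of $G$, we obtain
\begin{equation}\label{eq-h}
h(x)\le4e^{-\alpha d(x,Z)}\sup|\omega|,\qquad \int_M h(x)\,e^{\alpha d(x,Z)}\,dx\le4\int_M|\omega|.
\end{equation}
In particular $h\in L^2$.

Since $\W\ge1$, the equation $(\nabla^*\nabla+\W)\theta_\Omega=\omega$ has a solution on $\Omega$ that vanishes on $\partial\Omega$. Kato's inequality gives $(\Delta+1)|\theta_\Omega|\le|\omega|$ weakly, so $|\theta_\Omega|\le h$ by the maximum principle. By interior elliptic estimates, a subsequence converges to a smooth $2$-form $\theta$ on $M$ with
\[
\Delta\theta=\omega,\qquad|\theta|\le h.
\]
For any smooth form $\xi$ and compactly supported Lipschitz function $\zeta$, integration by parts gives
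\begin{equation}\label{eq-cacc}
\int\zeta^2\big(|d\xi|^2+|\delta\xi|^2\big)\le2\int\zeta^2\langle\Delta\xi,\xi\rangle+4\int|d\zeta|^2|\xi|^2.
\end{equation}
By completeness we can let $\zeta\nearrow1$ with $\sup|d\zeta|\to0$. The choice $\xi=\theta$ shows that $d\theta\in L^2$. Since $\Delta d\theta=d\omega=0$, the choice $\xi=d\theta$ then shows that $\delta d\theta=0$. Therefore $\tau=\delta\theta$ satisfies $d\tau=\omega$.

It remains to estimate $\tau$. We use the mean value inequality of Li and Schoen~\cite{LS}: under a lower Ricci bound, the value of a nonnegative subharmonic function at the center of a unit ball is at most a constant times its mean on that ball. Applied to $f(x)e^{\sqrt K s}$ on $M\times\RR$, it gives $f(x)\le C\avg_{B_1(x)}f$ whenever $f\ge0$ and $\Delta f\le Kf$ weakly on $B_1(x)$.

Suppose that $d(x,Z)\ge4$. On $B_4(x)$ both $\theta$ and $\tau$ are harmonic, so the Bochner formulas give $\Delta|\theta|\le0$ and $\Delta|\tau|\le K|\tau|$ there. We apply the mean value inequality to $|\tau|$, then \eqref{eq-cacc} to $\theta$, then the mean value inequality to $|\theta|$. Comparing volumes of nearby balls by Bishop--Gromov, we get
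\[
\sup_{B_1(x)}|\tau|\ \le\ C\Big(\avg_{B_2(x)}|\tau|^2\Big)^{1/2}\ \le\ C\sup_{B_3(x)}|\theta|\ \le\ C\avg_{B_4(x)}h.
\]
The first bound in \eqref{eq-h} now gives (1). For (2), the balls $B_4(y)$ with $y\in Y$ have volume at least $v$, and they lie at distance at least $\rho-4$ from $Z$. By Bishop--Gromov, no point belongs to more than $C$ of them. So (2) follows from the second bound in \eqref{eq-h}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-gen}]
We use two scales, $L\ge9$ and $D\ge8(L+2)$, to be chosen at the end. Suppose that a component $A$ of the shell has diameter greater than $(\beta+1)D$. Since $A$ is connected, it contains points $x_0,\dots,x_{\beta+1}$ with $d(x_0,x_i)=iD$. Any two of them are at least $D$ apart, and in particular $r>D/2-1$. Let $\eta_i$ be a unit-speed minimizing geodesic from $p$ to $x_i$.

We join the points $x_i$ by paths that do not revisit any place too often. Extend $\{x_i\}$ to a maximal $\frac13$-separated subset $Y\subset A$. The balls of radius $\frac13$ around the points of $Y$ cover the connected set $A$. So $x_{j-1}$ and $x_j$ are joined by a sequence of \emph{distinct} points of $Y$ in which consecutive points are less than $1$ apart. Let $\gamma_j$ be a broken minimizing geodesic through this sequence. Whatever its length, every $1$-form $\tau$ satisfies
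\begin{equation}\label{eq-path}
\int_{\gamma_j}|\tau|\le\sum_{y\in Y}\ \sup_{B_1(y)}|\tau|.
\end{equation}

The $\beta+1$ triangles $\eta_{j-1}+\gamma_j-\eta_j$ are linearly dependent in $H_1(M;\RR)$. Hence there is a null-homologous cycle
\[
c=\sum_{j=1}^{\beta+1}t_j\gamma_j+\sum_{i=0}^{\beta+1}s_i\eta_i,\qquad s_i=t_{i+1}-t_i,\quad t_0=t_{\beta+2}=0,
\]
with the $t_j$ not all zero. Normalize it so that $|s_i|\le1$ for all $i$ and $s_\ell=1$ for some $\ell$. Then $|t_j|\le\beta+1$ for all $j$. We will construct a closed $1$-form whose integral over $c$ is close to $1$.

Put $r_0=r-D/4>1$ and $q=\eta_\ell(r_0)$. We claim that
\begin{equation}\label{eq-far}
d(q,A)\ge D/4-1,\qquad d(q,\eta_i)\ge D/4-1\quad\text{for }i\ne\ell.
\end{equation}
The first inequality follows by comparing distances to $p$. For the second, let $e\in\eta_i$. Then $d(p,e)\ge r_0-d(q,e)$, and so $d(e,x_i)\le D/4+1+d(q,e)$. Since $d(x_\ell,q)\le D/4+1$, we get $D\le d(x_\ell,x_i)\le D/2+2+2d(q,e)$, as claimed.

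From smooth approximations of the two distance functions $d(p,\cdot)$ and $d(q,\cdot)$ we build smooth functions $u$ and $\chi$, with $|du|,|d\chi|\le2$ and $0\le\chi\le1$, such that:
\begin{itemize}
\item $u=0$ where $d(p,\cdot)\le r_0-1$, and $u=1$ where $d(p,\cdot)\ge r_0+1$;
\item $\chi=1$ on $B_L(q)$, and $\chi=0$ outside $B_{L+1}(q)$.
\end{itemize}
The $1$-form $\sigma=\chi\,du$ plays the role of a piece of the sphere of radius $r_0$ around $p$. Along $\eta_\ell$ we have $\chi=1$ wherever $du\neq0$, so $\int_{\eta_\ell}\sigma=1$. By \eqref{eq-far}, $\sigma$ vanishes along the other $\eta_i$ and along all the $\gamma_j$. Thus
\[
\int_c\sigma=1.
\]
The boundary of this piece is the closed form $\omega=d\sigma=d\chi\wedge du$. It is supported in
\[
Z=\{x:\ |d(p,x)-r_0|\le1,\ \ L\le d(q,x)\le L+1\}.
\]
We have $|\omega|\le4$, and volume comparison gives $\int|\omega|\le V$ for some $V=V(n,K,L)$. Let $\tau$ be the filling of $\omega$ provided by Lemma~\ref{lem-fill}, with $\tau=0$ if $\omega=0$. Then $\sigma-\tau$ is closed and $c$ is null-homologous, so
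\begin{equation}\label{eq-one}
\int_c\tau=\int_c\sigma=1.
\end{equation}
We now bound the contribution of each part of $c$ to the left side.

First consider $\eta_\ell$. The distance from $\eta_\ell(s)$ to $Z$ is at least $|s-r_0|-1$, and also at least $L-|s-r_0|$. Taking weighted averages of these bounds, we see that it is at least $(L-1)/2\ge4$, and at least $(|s-r_0|+L-2)/3$. Part (1) of the lemma gives
\[
\int_{\eta_\ell}|\tau|\le Ce^{-\alpha L/3}.
\]

Next let $i\ne\ell$. The distance from $\eta_i(s)$ to $Z$ is at least $|s-r_0|-1$. By \eqref{eq-far} it is also at least $D/4-L-2\ge D/8\ge4$. Averaging these bounds and using part (1) again, we get
\[
\int_{\eta_i}|\tau|\le Ce^{-\alpha D/16}.
\]

Finally, \eqref{eq-far} gives $d(Y,Z)\ge D/8$. By \eqref{eq-path} and part (2) of the lemma,
\[
\int_{\gamma_j}|\tau|\le\frac{CV}{v}e^{-\alpha D/8}.
\]

Combining these three estimates with \eqref{eq-one} yields
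\[
1\le Ce^{-\alpha L/3}+C(\beta+1)e^{-\alpha D/16}+\frac{CV(\beta+1)^2}{v}e^{-\alpha D/8}.
\]
Choose $L=L(n,K)$ so that the first term is less than $\frac13$; this fixes $V$. Then take $D=C'\log((\beta+2)/v)$, with $C'=C'(n,K)$ so large that $D\ge8(L+2)$ and the other two terms are each less than $\frac13$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm-width} and~\ref{thm-group}]
Let $M$ be as in Theorem~\ref{thm-width}. By \eqref{eq-MW}, Theorem~\ref{thm-gen} applies to it. Cover $M$ by the components of the shells $\{|d(p,\cdot)-j|<1\}$, for $j=0,1,2,\dots$. No point lies in three of these open sets, so their nerve $N$ is a graph. A partition of unity gives a map $M\to N$, each fiber of which lies in one member of the cover. This proves Theorem~\ref{thm-width}.

For Theorem~\ref{thm-group}, rescale the closed manifold so that its isotropic curvature is at least $1$, and let $M$ be its universal cover. Then $\beta=0$, and suitable $K$ and $v$ exist by cocompactness. The members of the cover above are connected, so $\pi_1(M)\to\pi_1(N)$ is onto and $N$ is a tree. They have uniformly bounded diameter, and every ball of radius $\frac12$ lies in one of them, so $M$ is quasi-isometric to $N$. The deck group is therefore a finitely generated group quasi-isometric to a tree. By a standard consequence of the theorems of Stallings and Dunwoody, every such group is virtually free (see~\cite{Ant}).
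\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
By Theorem~\ref{thm-group}, some orientable finite cover has free fundamental group. Gadgil and Seshadri~\cite{GS} proved that a closed orientable manifold of dimension $n\ge5$ with positive isotropic curvature and free fundamental group is homeomorphic to a connected sum of copies of $S^{n-1}\times S^1$; the simply connected case is~\cite{MM}. The isotopy classes of smooth structures on a closed smoothable $6$-manifold are in bijection with $H^3(\,\cdot\,;\mathbb Z/2)$, by~\cite{KS}. This group vanishes for a connected sum of copies of $S^5\times S^1$.
\end{proof}

\begin{remark}\label{rem-W}
The same proof shows that a closed manifold of any dimension with $\W>0$ on $2$-forms has virtually free fundamental group. The classical Bochner argument under this hypothesis gives $b_2=0$.
\end{remark}

\begin{remark}
Setting $R=\infty$ in Example~\ref{ex} gives a complete metric on $\RR^2\times S^{n-2}$ with uniformly positive isotropic curvature, sectional curvature bounded below, and infinite $1$-width. So the lower volume bound is needed even for the qualitative conclusion of Theorem~\ref{thm-width}.
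\end{remark}

\section{Open questions}

The most pressing problem is that of odd dimensions. When $n=2m+1$, the formula for $\langle\W\varphi,\varphi\rangle$ in \eqref{eq-MW} acquires the additional term
\[
\sum_a\lambda_a^2\,(R_{2a-1,n,2a-1,n}+R_{2a,n,2a,n}),
\]
which may be negative. The proof of Theorem~\ref{thm-gen} uses the hypothesis on $\W$ only through Lemma~\ref{lem-fill}, so it would be enough to answer the following.

\begin{question}
Does Lemma~\ref{lem-fill} hold, with constants depending on the manifold, on the universal cover of every closed odd-dimensional manifold with positive isotropic curvature?
\end{question}

A positive answer would complete the proof of part (a) of Conjecture~\ref{conj}. As for part (b), Example~\ref{ex} shows that $v$ must appear in any corrected statement. We do not know whether the other two parameters are needed.

\begin{question}
Can the dependence on $\beta$, or on the lower Ricci bound, be removed from Theorem~\ref{thm-width}?
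\end{question}

\end{document}
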